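\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\pd}{\partial}
\newcommand{\wh}{\widehat}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}

\title[Multiplicity of Saffman--Taylor fingers]{On the multiplicity of traveling fingers in Hele-Shaw flow with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study fingers of air that advance at constant speed through a viscous fluid in a Hele-Shaw channel, with surface tension acting on the interface. Computations of Romero and Vanden-Broeck from the early 1980s indicate that each value of the McLean--Saffman surface tension parameter $\kappa$ admits infinitely many such fingers. We prove this for all sufficiently large $\kappa$. For every $n$ we construct a connected set of smooth fingers with exactly $n+1$ tips, over a range of $\kappa$ that does not depend on $n$, and we show that their relative widths obey $1-\lambda_n\sim 1/(n\sqrt{\kappa})$. It follows that a channel driven at a fixed flow rate carries at least $0.135\,B^{-1/2}$ distinct fingers whenever the dimensionless surface tension $B$ is small. The Riemann mapping reduces the problem to a pendulum equation with nonlocal forcing. The forcing acts as a damping of the pendulum, which resembles the hidden ellipticity that Nguyen and Stevenson found for traveling waves in porous media, and it supplies the a priori bounds for a Leray--Schauder continuation.
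\end{abstract}

\maketitle

\section{Introduction}

\subsection{Equations of motion and traveling ansatz}

We consider a fluid of viscosity $\mu$ held between two horizontal plates a distance $b$ apart, in an infinitely long channel of width $2a$. Air is pushed in from the left. The gap averaged velocity $v$ and the pressure $p$ obey Darcy's law and the incompressibility constraint,
\begin{equation}\label{darcy}
v=-\frac{b^2}{12\mu}\nabla p,\qquad \nabla\cdot v=0 .
\end{equation}
No fluid crosses the side walls, and $v\to Ve_1$ far ahead of the air, where $V>0$ is given. The interface moves with the normal velocity of the fluid, and on it $p=p_{\mathrm{air}}-Tk$. Here $T>0$ is the coefficient of surface tension and $k$ is the curvature, counted positive where the air is convex.

A \emph{Saffman--Taylor finger} is a solution in which the air fills a semi-infinite region that translates at a constant speed $U$ and leaves a layer of fluid at rest along each wall. If its asymptotic width is $2a\lambda$, then conservation of mass gives $V=\lambda U$. Two dimensionless measures of surface tension are in common use:
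\begin{equation}\label{params}
B=\frac{b^2T}{48\mu Va^2}\qquad\text{and}\qquad \kappa=\frac{\pi^2b^2T}{12\mu Ua^2(1-\lambda)^2}.
\end{equation}
The first is the one that an experimenter sets. The second is the only parameter in the equations of McLean and Saffman~\cite{MS}, in which $\lambda$ is an unknown. The question of this paper is how many fingers there are for a given $\kappa$ or $B$.

\subsection{Literature survey}

For $T=0$, Saffman and Taylor~\cite{ST} found an explicit finger of every width $\lambda\in(0,1)$. For $T>0$, McLean and Saffman~\cite{MS} computed a single branch of fingers. Romero~\cite{Rom} found further branches. Vanden-Broeck~\cite{VB} then gave numerical evidence that each $\kappa>0$ has a countably infinite family of solutions. Gardiner, McCue, and Moroney~\cite{GMM} observed that the higher members of this family develop several tips as the surface tension grows; see~\cite{GLM} for the same effect in bubbles.

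Formal asymptotics explain the family in two limits. For small surface tension it arises from exponentially small terms~\cite{CDHPP,HL,Sh,Tan,Ch}. For $\lambda$ close to $1$, Dombre and Hakim~\cite{DH} matched an arc that solves a pendulum equation to a thin film of Landau--Levich type~\cite{LL,Bre}, and obtained a countable set of branches. Their work is the closest to ours, and the division of the finger into a film and an oscillating core is taken from it. The pendulum equation also describes steady interfaces that have no film and no flow relative to them~\cite{AOC,EEM}.

Rigorous work has concentrated on small surface tension. In that regime Tanveer and Xie~\cite{TX} excluded fingers with $\lambda<1/2$. Xie and Tanveer~\cite{XT} showed that analytic symmetric fingers with $\lambda$ near $1/2$ exist exactly when the Stokes constant of an auxiliary differential equation vanishes, and they relied on earlier calculations for the zeros of that constant. See also Su~\cite{Su} for an earlier study of the existence question. We know of no previous proof that any value of $\kappa$ admits infinitely many fingers.

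Our method is related to the theory of forced traveling waves for Darcy flow in the stable configuration. Small waves were constructed by Nguyen and Tice~\cite{NT}, and large ones by Nguyen~\cite{Ng} with surface tension and by Brownfield and Nguyen~\cite{BN} at low speed. Nguyen and Stevenson~\cite{NS} obtained large waves without surface tension in three steps. They reduce the problem to one nonlocal equation with the Riemann mapping, uncover a hidden ellipticity in that equation, and continue solutions by degree theory. We carry the first and last of these steps over to the unforced and unstable problem above.

\subsection{Nondimensional, conformal, and nonlocal reformulations}\label{sec:reform}

We move with the finger, measure velocities in units of $U$, and measure lengths in units of $(b^2T/12\mu U)^{1/2}$. The channel becomes $\R\times(0,2L)$. If $\delta$ denotes the limiting thickness of the two layers, then
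\begin{equation}\label{dictionary}
\lambda=1-\frac{\delta}{L},\qquad \kappa=\frac{\pi^2}{\delta^2},\qquad B=\frac{1}{4L(L-\delta)}.
\end{equation}

Let $0<\delta<L$, and let $X$ be a function on $(\delta,2L-\delta)$ that is even about $L$ and tends to $-\infty$ at both ends. The interface is $\wh\Sigma=\{(X(y),y)\}$. The fluid domain $\wh\Omega$ is the channel with the set $\{\delta<y<2L-\delta,\ x\le X(y)\}$ removed. We call $(\delta,L,X)$ a \emph{finger} if $X$ is smooth and there is a velocity potential $\phi$, smooth up to the boundary, such that
\begin{equation}\label{finger}
\begin{cases}
\Delta\phi=0&\text{in }\wh\Omega,\\
\pd_y\phi=0&\text{on }\R\times\{0,2L\},\\
\pd_\nu\phi=e_1\cdot\nu\ \text{ and }\ \phi=k&\text{on }\wh\Sigma,\\
\nabla\phi\to\lambda e_1\text{ as }x\to+\infty,\quad \nabla\phi\to0\text{ as }x\to-\infty .
\end{cases}
\end{equation}
Here $\nu$ is a unit normal and $k=-X''/(1+X'^2)^{3/2}$. A finger has \emph{index} $n$ if $X$ has exactly $2n+1$ critical points, all nondegenerate. It then has $n+1$ tips. Fingers are topologized by convergence of $(\delta,L)$ and locally uniform convergence of $X$.

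Let $\Omega$ and $\Sigma$ be the parts of $\wh\Omega$ and $\wh\Sigma$ below the axis $y=L$. We parametrize $\Sigma$ by an arclength $s$ that increases with $y$, and we write its unit tangent as $(\cos\theta,\sin\theta)$ with $0<\theta<\pi$. Let $\Psi$ be the bounded harmonic function on $\Omega$ with
\begin{equation}\label{stream}
\Psi=0\text{ on the wall }\R\times\{0\},\qquad \Psi=\delta\text{ on the rest of }\pd\Omega .
\end{equation}
If $W=\Phi+i\Psi$ is holomorphic, then $W$ is the Riemann mapping of $\Omega$ onto the strip $\R\times(0,\delta)$. We write
\begin{equation}\label{polar}
dW/dz=Qe^{-i\vartheta},
\end{equation}
so that $Q=|\nabla\Psi|$ is the speed of the fluid relative to the finger. On $\Sigma$ we have $\vartheta=\theta$ and $d\Phi/ds=Q$. The function $\phi=x-\Phi$ satisfies all of~\eqref{finger} except the condition $\phi=k$. Differentiating that condition along $\Sigma$ gives
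\begin{equation}\label{pendulum}
\frac{d^2\theta}{ds^2}=\cos\theta-Q,\qquad \theta\to0\text{ as }s\to-\infty,\qquad \theta=\frac\pi2\text{ on the axis}.
\end{equation}
On the strip, $\log Q$ and $\vartheta$ are harmonic conjugates up to sign. Thus~\eqref{pendulum} is a single nonlocal equation for $\theta$, which is the McLean--Saffman system in another form. It describes a pendulum that starts from the horizontal position and is driven by $Q$.

\subsection{Main results and discussion}

Let
\begin{equation}\label{ell0}
\ell_0=\int_0^{\pi/2}\sqrt{\tfrac12\sin\theta}\,d\theta=\frac{\Gamma(3/4)^2}{\sqrt\pi}=0.8472\ldots
\end{equation}
The two theorems below are proved in Section~\ref{sec:synthesis}.

\begin{thm}[Connected sets of fingers of every index]\label{thm1}
There are constants $\delta_0,c,C>0$ with the following property. For every $n\in\N$ there is a connected set $\mathcal C_n$ of fingers of index $n$ such that the following hold.
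\begin{enumerate}
\item The thickness $\delta$ maps $\mathcal C_n$ onto $(0,\delta_0]$.
\item Every member of $\mathcal C_n$ satisfies
\[
c\,\delta^{2/3}\le\frac{L}{2n+1}-\ell_0\le C\big(\delta^{2/3}+\delta\log(n+1)\big).
\]
\item If $n\ge2$, then every member of $\mathcal C_n$ satisfies
\[
\Big|\frac{L}{2n+1}-\frac\pi2\Big|\le C(\delta\log n)^{-1/3}.
\]
\end{enumerate}
\end{thm}

For fixed $n$, the second item says that $1-\lambda$ is comparable to $(B_n-B)^{3/2}$ as $\delta\to0$, where $B_n=(2\ell_0(2n+1))^{-2}$. This is the power law predicted in~\cite{DH}. The main point of the theorem is that $\delta_0$ does not depend on $n$. That uniformity gives our second result.

\begin{thm}[Multiplicity of fingers]\label{thm2}
The following hold.
\begin{enumerate}
\item For every $\kappa\ge\pi^2/\delta_0^2$ there are infinitely many fingers with parameter $\kappa$. There is one of each index $n\in\N$, and their widths $\lambda_n$ satisfy
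\[
\lim_{n\to\infty}n(1-\lambda_n)=\kappa^{-1/2}.
\]
\item Let $N(B)$ be the number of integers $n$ for which there is a finger of index $n$ with parameter $B$. Then
\[
\liminf_{B\to0}\sqrt B\,N(B)\ge\frac1{4\ell_0}-\frac1{2\pi}>0.135 .
\]
\end{enumerate}
\end{thm}

The first item establishes the infinite family of~\cite{VB} for large $\kappa$ only. We do not treat $\kappa<\pi^2/\delta_0^2$, and we do not prove that the finger of a given index is unique. The second item applies to every sufficiently small $B$. The fingers that it counts have $\lambda$ close to $1$, so it makes no claim about the selection of $\lambda=1/2$.

We now describe the proof. The pendulum in~\eqref{pendulum} has the energy
\begin{equation}\label{energy}
E=\tfrac12k^2-\sin\theta,\qquad\text{with}\qquad dE=-Q\,d\theta .
\end{equation}
The interface is a graph over $y$ as long as $E<0$, and it can keep oscillating as long as $E>-1$. The passage through the film lowers $E$ from $0$ by an amount of order $\delta^{2/3}$. At height $y$ in the core we have $Q\lesssim\delta/y$. This bound is not integrable, and it allows $E$ to drift by $\delta\log n$ over $n$ oscillations. A perturbation argument therefore works only for $\delta\le\delta_0(n)$, and it yields finitely many fingers for each $\kappa$.

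A hidden damping, which resembles the hidden ellipticity of~\cite{NS}, removes this restriction. If we linearize~\eqref{pendulum} about a straight front along which the fluid slides with speed $Q_0$, we find the symbol
\[
1-\xi^2+iQ_0\operatorname{sgn}\xi .
\]
Its real part vanishes at the neutral wave number of the Saffman--Taylor instability. The sliding contributes an imaginary part, which keeps the symbol away from zero. In~\cite[Proposition~3.1]{NS} the wave speed plays the same role, and coercivity follows from testing with the positive and negative frequency parts of the unknown. We use a nonlinear identity with a similar effect. Since $\log Q-i\vartheta$ is holomorphic,
\[
\int Q\,d\theta=\iint Q|\nabla\vartheta|^2+\text{boundary terms},
\]
and the boundary terms are $O(\delta)$ however long the arc is. The nonlocal forcing is thus a damping, and $E$ cannot return to $0$. A second estimate shows that the damping is at most proportional to the amplitude, so that $E$ cannot reach $-1$.

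In Section~\ref{sec:prelim} we freeze $Q$, solve a truncated pendulum equation, and estimate the flow past the resulting curve. This defines a compact operator. In Section~\ref{sec:fixed} we find connected sets of its fixed points and show that the truncation is inactive on them. In Section~\ref{sec:refine} we compute $L$ and prove the theorems.

\subsection{Conventions of notation}

We let $\N=\{0,1,2,\dots\}$, identify $\R^2$ with $\mathbb C$, and write $D(z,r)$ for an open disc. Along the interface, a prime denotes $d/dy$, a dot denotes $d/ds$, and $t=y-\delta$. The letters $c$ and $C$ denote positive absolute constants, and $F\asymp G$ means $cG\le F\le CG$.

Three parameters are chosen in the following order. First comes a small absolute height $y_1$. It is restricted in Lemmas~\ref{lem:film} and~\ref{lem:filmflow}, only in terms of the constants in~\eqref{filmsize}, which do not depend on it. Other constants may depend on $y_1$. Next comes a number $M\ge1$, fixed in Proposition~\ref{prop:operator}. Last comes $\delta_0$. We always assume $0<\delta\le\delta_0$, with $M\delta_0^{1/3}$ below an absolute threshold that is lowered finitely many times. In Section~\ref{sec:prelim} the constants $c$ and $C$ do not depend on $M$. They never depend on $\delta$ or $n$.

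\section{Preliminaries}\label{sec:prelim}

\subsection{Trial curves and their geometry}

Let $\mathcal K$ be the closed ball of radius $M$ in $L^\infty(0,\infty)$, with the weak-$*$ topology. For $\rho\in\mathcal K$ we define the trial speed
\begin{equation}\label{trial}
q(y)=\frac\delta y+\frac{\delta\,t}{y(1+y)}\,\rho(t),\qquad y>\delta .
\end{equation}
It satisfies
\begin{equation}\label{qbounds}
|q|\le\frac{2M\delta}{y},\qquad\Big|q-\frac\delta y\Big|\le M\delta,\qquad \frac{t}{2y}\le1-q\le\frac{3t}{2y}.
\end{equation}
In terms of $u=1-\cos\theta$, the pendulum equation with a forcing $f$ in place of $Q$ reads
\begin{equation}\label{ode}
u''=\frac{1-u-f}{\sqrt{u(2-u)}},\qquad u(\delta)=u'(\delta)=0 .
\end{equation}
A solution with $0<u<2$ defines a curve through $\theta=\arccos(1-u)$ and $X(y)=\int_{y_1}^y\cot\theta$. Its curvature is $k=u'$. With $E$ as in~\eqref{energy}, we have
\begin{equation}\label{arc}
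\dot\theta=k,\qquad \dot k=\cos\theta-f,\qquad \dot E=-fk,\qquad \dot X-\dot k=f .
\end{equation}
We refer to the heights $(\delta,y_1]$ as the \emph{film} and to the heights above $y_1$ as the \emph{core}. In the film we take $f=q$.

\begin{lem}[The curve in the film]\label{lem:film}
Let $m(y)=t^2y^{-2/3}$. Problem~\eqref{ode} with $f=q$ has exactly one solution $u\in W^{2,\infty}(\delta,y_1)$ with $m/64\le u\le64m$. It satisfies $\theta<\pi/4$ and
\begin{equation}\label{filmsize}
\theta\asymp ty^{-1/3},\qquad k\asymp ty^{-2/3},\qquad \theta'\asymp y^{-1/3}.
\end{equation}
Moreover $-C\delta^{2/3}\le E\le0$ in the film, and $E(y_1)\le-4c_1\delta^{2/3}$ for an absolute constant $c_1>0$.
\end{lem}

\begin{proof}
Let $\mathcal I$ be the set of continuous functions on $(\delta,y_1]$ that lie between $m/64$ and $64m$. It is complete for the metric $\sup|\log(u/\tilde u)|$. We require $640y_1^{4/3}\le1$. By~\eqref{qbounds}, each $u\in\mathcal I$ then satisfies $u\le(1-q)/5$ and $u\le1/10$. The right side $F(y,u)$ of~\eqref{ode} therefore obeys
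\[
\tfrac1{32}y^{-2/3}\le F\le12y^{-2/3},\qquad
\Big|\frac{\pd\log F}{\pd\log u}\Big|=\frac{u}{1-q-u}+\frac{1-u}{2-u}\le\frac34 .
\]
Since $\tau y\le\delta+\tau t\le y$ for $0\le\tau\le1$, we also have
\[
\tfrac12m(y)\le\int_\delta^y(y-r)r^{-2/3}\,dr\le\tfrac94m(y),\qquad ty^{-2/3}\le\int_\delta^yr^{-2/3}\,dr\le3ty^{-2/3}.
\]
Hence $u\mapsto\int_\delta^y(y-r)F(r,u(r))\,dr$ maps $\mathcal I$ into itself and contracts distances by the factor $3/4$. This gives the unique solution. The bounds on $\theta$ and $k$ follow, and $\theta'=k/\sin\theta$.

Next, $-E(y)=\int_\delta^yq\theta'$. By~\eqref{filmsize},
\[
\int_\delta^y\frac\delta r\,\theta'(r)\,dr\asymp\delta\big(\delta^{-1/3}-y^{-1/3}\big),
\]
and by~\eqref{qbounds} this integral differs from $-E(y)$ by at most $M\delta$. So $E\ge-C\delta^{2/3}$ throughout, and $E\le-c\delta^{2/3}$ for $y\ge8\delta$. For $y\le8\delta$ we have $q>0$, and hence $E\le0$.
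\end{proof}

In the core we switch the forcing off when the energy nears either end of $(-1,0)$. With $\zeta(r)=\min\{1,(r-1)_+\}$, we set
\begin{equation}\label{cutoff}
f=\zeta\Big(\frac{-E}{c_1\delta^{2/3}}\Big)\,\zeta\big(8(1+y)(1+E)\big)\,q\qquad\text{for }y>y_1 .
\end{equation}
We write $\beta=\theta-\pi/2$ and define the amplitude $A=\sqrt{1+E}$. A \emph{crossing} is a point of the curve where $\beta=0$, and a \emph{turning point} is one where $k=0$. The film contains neither.

\begin{lem}[The curve in the core]\label{lem:core}
The solution of Lemma~\ref{lem:film} extends uniquely to a solution of~\eqref{ode} and~\eqref{cutoff} on $(\delta,\infty)$. In the core the following hold.
\begin{enumerate}
\item We have $E\le-c_1\delta^{2/3}$ and $A^2\ge1/(8(1+y))$. Furthermore,
\begin{equation}\label{amp}
A^2\asymp k^2+\beta^2,\qquad |\dot A|\le|f|\le CM\delta/y\le CM\delta A^2 .
\end{equation}
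\item Crossings and turning points alternate forever, beginning with a crossing at arclength at most $\pi$ from height $y_1$. Consecutive ones are separated by an arclength between $\pi/4$ and $\pi$. At a crossing $|k|=\sqrt2A>0$.
\end{enumerate}
\end{lem}

\begin{proof}
For $0<u<2$ the equation is locally Lipschitz in $(u,u')$, and it is bounded and measurable in $y$. Thus there is a unique local extension. The first two inequalities hold at $y_1$. On an interval where one of them fails we have $f=0$, so $E$ is constant. Since $1/(1+y)$ decreases, neither can begin to fail. Consequently $\sin\theta\ge c_1\delta^{2/3}$ and $|k|\le\sqrt2$, and the solution is global. The bounds~\eqref{amp} follow from $A^2=\frac12k^2+1-\cos\beta$, \eqref{qbounds}, and~\eqref{arc}.

Write $(-\beta,k)=R(\cos\alpha,\sin\alpha)$ with $R>0$ and $0<\alpha(y_1)<\pi/2$. Since $\dot k=-\sin\beta-f$ and $|\beta|<\pi/2$,
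\[
\dot\alpha=\frac{k^2+\beta\sin\beta+\beta f}{k^2+\beta^2}\in\Big[\frac2\pi-CM\delta,\,1+CM\delta\Big]\subset\Big[\frac12,2\Big].
\]
Crossings and turning points occur at the odd and even multiples of $\pi/2$ for $\alpha$, respectively. This proves the second item.
\end{proof}

Let $Y_0<Y_1<\cdots$ be the heights of the crossings. We fix $n\in\N$, set $L=Y_n$, cut the curve at height $L$, and reflect it across $y=L$. The result is the \emph{trial curve} $\wh\Sigma$. It is of class $C^{2,1}$, because $\theta(L)=\pi/2$ and $\dot k$ is bounded. By~\eqref{filmsize}, $X$ is increasing in the film and $X\to-\infty$ as $y\to\delta$. We define $\wh\Omega$, $\Omega$, and $\Sigma$ as in Section~\ref{sec:reform}.

\begin{lem}[Uniform geometry]\label{lem:geom}
On the part of $\Sigma$ above height $y_1/8$ the following hold.
\begin{enumerate}
\item We have $|k|\le\sqrt2$ and $|\dot k|\le2$. An arc of length $\tau\le1$ gains height at least $c\tau^3$.
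\item For $y\le\tilde y$, the arc between these heights has length at most $C(1+\tilde y-y)$, and
\begin{equation}\label{logsum}
\int_{y}^{\tilde y}\frac{ds}{y(s)}\le C\Big(\frac1y+\log\frac{\tilde y}{y}\Big).
\end{equation}
\item We have $|X(\tilde y)-X(y)|\le4+|\tilde y-y|/2$. If $1/2\le\tilde y/y\le2$, then $|X(\tilde y)-X(y)|\le4$.
\end{enumerate}
\end{lem}

\begin{proof}
Here $E\le0$ and $|f|\le1/2$, which gives the bounds on $k$ and $\dot k$. The function $S=\dot y=\sin\theta$ satisfies $k^2\le2S$, and so
\[
\ddot S=-k^2S+\cos\theta\,(\cos\theta-f)\ge\tfrac12-3S .
\]
Test this inequality against a nonnegative bump function rescaled to an arc of length $\tau$. Integrating by parts gives $C\tau^{-2}\int S\,ds\ge c\tau$, which is the first item. An arc that gains height at most $1$ therefore has length at most $C$. Summing over such arcs gives the second item. Finally, \eqref{arc} yields $|X(\tilde y)-X(y)|\le2\sqrt2+\int|f|\,ds$, and the third item follows from~\eqref{qbounds} and~\eqref{logsum}.
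\end{proof}

Height is monotone along $\wh\Sigma$. The first item thus shows that, around each of its points with height in $[y_1/4,L]$, the whole of $\wh\Sigma$ meets a disc of absolute radius in a single graph with bounded $C^{2,1}$ norm. The interior and boundary estimates of~\cite[Corollaries~6.7 and~8.36]{GT} then provide an absolute $r_0\in(0,y_1/8)$ with the following property. Let $z$ be a point of the closure of $\wh\Omega$ with height in $[y_1/2,L]$. Let $v$ be harmonic in $\wh\Omega\cap D(z,r_0)$, with boundary values $g$ on $\wh\Sigma\cap D(z,r_0)$. Then
\begin{align}
\|v\|_{C^{1,1/2}(\wh\Omega\cap D(z,r_0/2))}&\le C\big(\sup|v|+\|g\|_{C^{1,1}}\big),\label{S1}\\
|\nabla^2v(z)|&\le C\sup|v|\qquad\text{if }g=0.\label{S2}
\end{align}

\subsection{Estimates on the flow and definition of the nonlinear operator}

For a trial curve, let $\Psi$ be the bounded harmonic function determined by~\eqref{stream}. It exists by Perron's method. It is unique, and $0<\Psi<\delta$, because bounded subharmonic functions on a subdomain of a strip obey the maximum principle. We extend it to $\wh\Omega$ by $\Psi(x,2L-y)=2\delta-\Psi(x,y)$. The extension is harmonic, equals $\delta$ on $\wh\Sigma$, and is of class $C^{2,1/2}$ up to the boundary. We set $Q=|\nabla\Psi|$ and abbreviate $Q(X(y),y)$ to $Q(y)$.

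\begin{lem}[The flow in the film]\label{lem:filmflow}
For $\delta<y\le y_1/2$ we have $|Q(y)-\delta/y|\le C\delta t/y$. Moreover, $\nabla\Psi\to e_2$ as $x\to-\infty$.
\end{lem}

\begin{proof}
Write the film part of $\Sigma$ as a graph $y=\eta(x)$ over $x\le0$, and in this proof let $t=\eta(x)-\delta$. By~\eqref{filmsize},
\begin{equation}\label{eta}
0<\eta_x\le Ct\eta^{-1/3},\qquad 0<\eta_{xx}\le Ct\eta^{-2/3}.
\end{equation}
On the region $\{x<0,\ 0<y<\eta(x)\}$ consider
\[
g=\Psi-\delta y/\eta\qquad\text{and}\qquad\psi=t\,(2-y^2/\eta^2).
\]
The function $g$ vanishes on the top and the bottom, and $|g|\le\delta$. From~\eqref{eta},
\[
|\Delta g|\le C\delta t\eta^{-5/3},\qquad \psi_{yy}=-2t\eta^{-2},\qquad|\psi_{xx}|\le C\big(\eta_{xx}+\eta_x^2/\eta\big)\le Ct\eta^{-2/3}.
\]
If $y_1$ is small, then $\Delta\psi\le-t\eta^{-2}$. Also $\psi\ge t>0$, and $\psi\ge y_1/2$ at $x=0$. The maximum principle applied to $C\delta\psi\pm g$ gives $|g|\le C\delta t$.

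Fix $x_0$ with $\eta_0=\eta(x_0)\le y_1/2$. By~\eqref{eta}, if $y_1$ is small, then on the interval $|x-x_0|\le\eta_0$ both $t$ and $\eta$ stay within a factor $3/2$ of their values at $x_0$. After dilation by $1/\eta_0$, the top boundary over this interval is a graph with bounded $C^2$ norm. The gradient estimate up to the boundary for Poisson's equation gives
\[
|\nabla g(x_0,\cdot)|\le C\big(\eta_0^{-1}\sup|g|+\eta_0\sup|\Delta g|\big)\le C\delta t/\eta_0 .
\]
On $\Sigma$ we have $|\nabla(\delta y/\eta)|=(\delta/\eta)\sqrt{1+\eta_x^2}$ and $\eta_x^2\le Ct$. This proves the first claim. The second holds because $t\to0$ as $x\to-\infty$.
\end{proof}

To the right of the finger, $\Psi-\delta y/L$ is a bounded harmonic function in a half strip that vanishes on both sides. Hence
\begin{equation}\label{ahead}
\nabla\Psi\to(\delta/L)e_2\qquad\text{as }x\to+\infty ,
\end{equation}
and $\nabla\Psi$ is bounded. On $\Sigma$, Hopf's lemma gives $\nabla\Psi=Q(-\sin\theta,\cos\theta)$ with $Q>0$. So $\pd_x\Psi<0$ on $\Sigma$ and $\pd_x\Psi=0$ on the rest of $\pd\Omega$, and therefore $\pd_x\Psi<0$ in $\Omega$. It follows that~\eqref{polar} defines a harmonic function $\vartheta:\Omega\to(0,\pi)$, with boundary values $\theta$ on $\Sigma$. The Cauchy--Riemann equations read
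\begin{equation}\label{CR}
\pd_x\log Q=-\pd_y\vartheta,\qquad\pd_y\log Q=\pd_x\vartheta .
\end{equation}
In particular $|\nabla Q|=Q|\nabla\vartheta|\le|\nabla^2\Psi|$.

\begin{lem}[The flow in the core]\label{lem:coreflow}
The following hold.
\begin{enumerate}
\item For $y_1/2\le y\le L$ we have $Q(y)\le C\delta/y$.
\item For $y_1\le y\le L$ and $d>0$ we have $|\nabla^2\Psi(X(y)+d,y)|\le C\delta\min\{y^{-1},d^{-2}\}$.
\item If $y\ge y_1$ and $y+\sqrt y\le L$, then $|\dot Q(y)|\le C\delta A(y)/y$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $z_0=X(y)+iy$ and $0<R\le y/2$, and let $\mathcal S$ be the horizontal strip of half width $R$ centered on $z_0$. Suppose that $0\le v\le1$ is continuous and subharmonic in $\Omega\cap\mathcal S$ and tends to zero on $\pd\Omega\cap\mathcal S$. We claim that
\begin{equation}\label{barrier}
v(z)\le C(1+|z-z_0|)/R .
\end{equation}
Indeed, the extension of $v$ by zero is subharmonic in $\mathcal S$. By Lemma~\ref{lem:geom} it vanishes for $x\le X(y)-4$. In the right half of $D(z_0-4,R)$ it therefore lies below the harmonic measure of the circular arc, which is at most $C|z-z_0+4|/R$. Elsewhere the claim is trivial.

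Apply~\eqref{barrier} with $v=1-\Psi/\delta$ and $R=y/2$. Using the reflection and the bound $|\delta-\Psi|\le\delta$, we obtain
\begin{equation}\label{growth}
|\delta-\Psi(z)|\le C\delta(1+|z-z_0|)/y\qquad\text{for all }z\in\wh\Omega .
\end{equation}
Together with~\eqref{S1} and~\eqref{S2}, this proves the first item, and the second item for $d\le16$.

Let $d\ge16$. The function $\Psi-\delta y/L$ is bounded by $\delta$ in $\Omega$ and vanishes on the wall and the axis. Repeated odd reflection extends it harmonically to the union of the mirror images of $\Omega$. By the third item of Lemma~\ref{lem:geom} and the monotonicity of $X$ in the film, every $\tilde y\in(\delta,L]$ with $|\tilde y-y|\le d/2$ satisfies $X(\tilde y)\le X(y)+d/2$. So the extension is harmonic in $D(z_0+d,d/2)$, and $|\nabla^2\Psi(z_0+d)|\le C\delta d^{-2}$. If also $d\le y$, then this disc lies in $\wh\Omega$, and~\eqref{growth} gives the bound $C\delta/(yd)$. If $d\ge y$, then $d^{-2}\le y^{-1}$. This proves the second item.

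For $y\le4$ we have $A\ge c$, so the third item follows from the second. Let $y\ge4$ and $R=\sqrt y$. By~\eqref{amp} and~\eqref{logsum}, $A$ varies by at most $CM\delta y^{-1/2}\le A(y)$ along $\Sigma\cap\mathcal S$. On this arc, therefore,
\[
|\beta|+|k|+|\dot k|\le C_1A(y)
\]
with $C_1$ absolute. The strip $\mathcal S$ meets neither the wall nor the axis. We may thus apply~\eqref{barrier} to $v=\pi^{-1}(|\vartheta-\pi/2|-C_1A(y))_+$. Since $y^{-1/2}\le CA(y)$, this gives $|\vartheta-\pi/2|\le CA(y)$ in $\Omega\cap D(z_0,r_0)$. Now~\eqref{S1} yields $|\nabla\vartheta(z_0)|\le CA(y)$, and $|\dot Q|\le Q|\nabla\vartheta|$ finishes the proof.
\end{proof}

We set $Q(y)=0$ for $y>L$ and define
\begin{equation}\label{operator}
\mathbf F_n(\delta,\rho)(t)=\frac{y(1+y)}{\delta\,t}\Big(Q(y)-\frac\delta y\Big),\qquad y=\delta+t .
\end{equation}
By~\eqref{trial}, a fixed point $\rho=\mathbf F_n(\delta,\rho)$ has $q=Q$ almost everywhere.

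\begin{prop}[Mapping properties of the operator]\label{prop:operator}
There is an absolute choice of $M$ such that, for every $n\in\N$, the map $\mathbf F_n:(0,\delta_0]\times\mathcal K\to\mathcal K$ is well defined and continuous. The triple $(\delta,L,X)$ also depends continuously on $(\delta,\rho)$.
\end{prop}

\begin{proof}
Lemma~\ref{lem:filmflow} and the first item of Lemma~\ref{lem:coreflow} give $|\mathbf F_n(\delta,\rho)|\le C$, with $C$ independent of $M$. We take $M=\max\{1,C\}$.

The set $\mathcal K$ is metrizable, so it suffices to consider a sequence $(\delta_j,\rho_j)\to(\delta,\rho)$. The solutions $u_j(\delta_j+\cdot)$ are bounded in $W^{2,\infty}$ on bounded intervals. Hence a subsequence converges in $C^1_{\mathrm{loc}}[0,\infty)$. The right sides of~\eqref{ode} are uniformly bounded. They are affine in $\rho_j$, with coefficients that converge boundedly almost everywhere away from $t=0$. So the limit solves~\eqref{ode} and~\eqref{cutoff} for $(\delta,\rho)$, and it lies between $m/64$ and $64m$ in the film. By uniqueness it is $u(\delta+\cdot)$, and the whole sequence converges.

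Crossings are simple zeros of $u-1$, so $L_j\to L$. The trial curves thus converge locally in $C^2$, with uniform local $C^{2,1}$ bounds. By the Schauder estimates, a subsequence of the $\Psi_j$ converges, along with the gradients and locally up to the boundary, to a bounded solution of~\eqref{stream} in $\Omega$. That solution is $\Psi$. Hence $Q_j(\delta_j+t)\to Q(\delta+t)$ for every $t\ne L-\delta$. Dominated convergence gives weak-$*$ convergence of $\mathbf F_n(\delta_j,\rho_j)$.
\end{proof}

From now on $M$ is an absolute constant.

\section{Analysis of solutions to the fixed point equation}\label{sec:fixed}

\subsection{Construction of the connected sets of solutions}

We use the continuation theorem of Leray and Schauder~\cite{LS,Bro} in the following form. Let $H$ be a Banach space, let $I$ be a compact interval, and let $F:I\times H\to H$ be continuous with relatively compact range. Then $\{(\delta,h):h=F(\delta,h)\}$ has a compact connected subset that projects onto $I$.

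\begin{prop}[Existence of connected sets of fixed points]\label{prop:connected}
For each $n\in\N$ there is a connected set $\mathcal F_n\subset(0,\delta_0]\times\mathcal K$ that projects onto $(0,\delta_0]$ and on which $\rho=\mathbf F_n(\delta,\rho)$.
\end{prop}

\begin{proof}
Let $\{g_j\}$ be dense in the unit ball of $L^1(0,\infty)$. The affine map $\rho\mapsto(2^{-j}\int\rho g_j)_j$ identifies $\mathcal K$ with a compact convex subset of $\ell^2$. We extend $\mathbf F_n(\delta,\cdot)$ to $\ell^2$ by composing it with the nearest point projection onto this subset. The continuation theorem gives a compact connected set of fixed points over each interval $[\delta_0/j,\delta_0]$ with $j\ge2$.

Adjoin a point $\infty$ to $(0,\delta_0]\times\mathcal K$, representing $\delta=0$. The result is a compact metric space. A subsequence of our sets converges in the Hausdorff distance to a continuum $\mathcal G$. This continuum contains $\infty$ and a point with $\delta=\delta_0$, and its points other than $\infty$ are fixed points. Let $\mathcal F_n$ be a component of $\mathcal G\setminus\{\infty\}$ that meets $\delta=\delta_0$. The boundary bumping theorem~\cite[Chapter~V]{Nad} states that each component of a proper open subset of a continuum accumulates at the boundary of that subset. So $\infty$ lies in the closure of $\mathcal F_n$, which proves the claim.
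\end{proof}

\subsection{Hidden damping and removal of the truncation}

The next estimate holds for every trial curve. Its error term does not depend on the length of the arc.

\begin{prop}[Hidden damping]\label{prop:damping}
For $y_1\le y<\tilde y\le L$, let $\Omega(y,\tilde y)$ be the part of $\Omega$ between these heights. Then
\begin{equation}\label{damping}
\Big|\int_y^{\tilde y}Q\,d\theta-\iint_{\Omega(y,\tilde y)}Q|\nabla\vartheta|^2\Big|\le C\delta y^{-1/2}.
\end{equation}
\end{prop}

\begin{proof}
By monotone convergence we may assume $\tilde y<L$. The region $\Omega(y,\tilde y)$ is bounded by an arc of $\Sigma$ and by two horizontal rays $\mathcal R_y$ and $\mathcal R_{\tilde y}$, which we orient to the right. By~\eqref{CR},
\[
d(Q\,d\vartheta)=-Q|\nabla\vartheta|^2\,dx\wedge dy .
\]
Apply Stokes' theorem to the part of the region to the left of a vertical line, and send that line to $+\infty$. Its contribution vanishes, since $Q|\nabla\vartheta|\le|\nabla^2\Psi|$ tends to zero by Lemma~\ref{lem:coreflow}. We obtain
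\[
\int_y^{\tilde y}Q\,d\theta=\iint_{\Omega(y,\tilde y)}Q|\nabla\vartheta|^2+\int_{\mathcal R_y}Q\,d\vartheta-\int_{\mathcal R_{\tilde y}}Q\,d\vartheta .
\]
By the same lemma, each ray contributes at most $C\delta\int_0^\infty\min\{y^{-1},r^{-2}\}\,dr\le C\delta y^{-1/2}$.
\end{proof}

\begin{prop}[Fixed points are fingers]\label{prop:fingers}
If $\rho=\mathbf F_n(\delta,\rho)$, then $f=Q$ almost everywhere on $(\delta,L)$, and $(\delta,L,X)$ is a finger of index $n$.
\end{prop}

\begin{proof}
Let $y_2\le L$ be the largest height such that
\begin{equation}\label{boot}
E\le-2c_1\delta^{2/3}\quad\text{and}\quad A^2\ge\frac1{4(1+y)}\qquad\text{on }[y_1,y_2].
\end{equation}
Both inequalities are strict at $y_1$, by Lemma~\ref{lem:film}. On $[y_1,y_2]$ the cutoffs in~\eqref{cutoff} equal $1$, so $f=Q$. We show that both inequalities are strict at $y_2$ as well, which forces $y_2=L$.

For the first, Proposition~\ref{prop:damping} gives
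\[
E(y_2)=E(y_1)-\int_{y_1}^{y_2}Q\,d\theta\le-4c_1\delta^{2/3}+C\delta\le-3c_1\delta^{2/3}.
\]

For the second, consider the corrected energy $G=A^2+Q\beta$ on $[y_1,y_2]$. By~\eqref{amp} we have $G=(1+O(\delta))A^2$, and by~\eqref{arc} we have $\dot G=\dot Q\beta$. As long as $y+\sqrt y\le L$, the third item of Lemma~\ref{lem:coreflow} shows that
\[
|\dot G|\le C\delta A^2/y\le C\delta G/y .
\]
We integrate using~\eqref{logsum} and recall that $A(y_1)^2\ge1-C\delta^{2/3}$. In this range of heights we find
\[
A(y)^2\ge(1-C\delta^{2/3})(1+y)^{-C\delta}.
\]
The remaining heights satisfy $L\le y+\sqrt y\le Cy$, and they fill an arc of length at most $C\sqrt L$. On that arc $|\dot A|/A\le C\delta/(yA)\le C\delta L^{-1/2}$, so $\log A$ changes by at most $C\delta$. Altogether $A(y_2)^2\ge\frac12(1+y_2)^{-1/2}$, and the second inequality in~\eqref{boot} is strict.

We have shown that $\dot k=\cos\theta-Q$ along $\Sigma$. The domain $\wh\Omega$ is simply connected, so there is a function $\Phi$ on it for which $\Phi+i\Psi$ is holomorphic. This function is even about $y=L$, and $\dot\Phi=Q$ on $\Sigma$. We choose its additive constant so that $k=X-\Phi$ on $\Sigma$. By symmetry this identity holds on all of $\wh\Sigma$. If $\wh\Sigma$ is of class $C^{j,1/2}$ with $j\ge2$, then so is $\Phi$ up to the boundary, and the identity shows that $\wh\Sigma$ is of class $C^{j+2,1/2}$. Hence $\wh\Sigma$ and $\Phi$ are smooth.

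Let $\phi=x-\Phi$. It is harmonic and equals $k$ on $\wh\Sigma$. The Neumann conditions in~\eqref{finger} hold because $\Psi$ is constant on each wall and on $\wh\Sigma$. The conditions at infinity follow from Lemma~\ref{lem:filmflow} and~\eqref{ahead}. Finally, the critical points of $X$ are $Y_0,\dots,Y_n=L$ and their mirror images. They are nondegenerate by Lemma~\ref{lem:core}, so the index is $n$.
\end{proof}

\section{Further refinements}\label{sec:refine}

\subsection{Decay and wavelength of the oscillations}

Throughout this subsection we consider a finger obtained from a fixed point. The damping in Proposition~\ref{prop:damping} is strict, and it makes the oscillations die out far from the wall.

\begin{lem}[Decay of the amplitude]\label{lem:decay}
There is an absolute $y_*>1$ such that $A(y)^2\le C(\delta\log y)^{-1/3}$ for $y_*\le y\le L$.
\end{lem}

\begin{proof}
Since $d(A^2)=-Q\,d\theta$ and $0<A<1$, Proposition~\ref{prop:damping} gives
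\begin{equation}\label{monotone}
\iint_{\Omega(y_1,L)}Q|\nabla\vartheta|^2\le2,\qquad A(\tilde y)^2\le A(y)^2+C\delta y^{-1/2}\quad\text{for }y_1\le y\le\tilde y\le L .
\end{equation}

Let $z_0=X(Y)+iY$ be a crossing with $4\le Y\le L/2$. We first bound $Q$ from below near $z_0$. By~\eqref{arc}, $X-k$ is increasing. With Lemma~\ref{lem:geom}, this shows that $X\le X(Y)+4$ on $(\delta,2Y]$. So $\Omega$ contains the half strip $\{x>X(Y)+4,\ 0<y<2Y\}$. There $1-\Psi/\delta$ is at least the harmonic measure of the bottom side. Scaling and Hopf's lemma give
\[
\delta-\Psi(z_0+5)\ge c\delta/Y .
\]
By~\eqref{S1}, $\vartheta$ is bounded in $C^{1,1/2}$ near the segment from $z_0$ to $z_0+5$. By~\eqref{CR}, $Q\asymp Q(z_0)$ on this segment and in $\Omega\cap D(z_0,c)$. Integrating $\nabla\Psi$ along the segment gives $\delta-\Psi(z_0+5)\le CQ(z_0)$. Hence $Q\ge c\delta/Y$ in $\Omega\cap D(z_0,c)$.

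Next, $|\nabla\vartheta(z_0)|\ge|k(Y)|=\sqrt2A(Y)$. The $C^{1,1/2}$ bound implies that $|\nabla\vartheta|\ge A(Y)$ in $\Omega\cap D(z_0,cA(Y)^2)$, a set of area at least $cA(Y)^4$. Consecutive crossings differ in height by an amount between $c$ and $2\pi$, so we may take these discs to be disjoint. The first bound in~\eqref{monotone} now yields
\[
\sum_{4\le Y_j\le L/2}\frac{\delta}{Y_j}A(Y_j)^6\le C .
\]
Let $y\le L$ be large. The sum of $1/Y_j$ over the crossings in $[\sqrt y,y/2]$ is at least $c\log y$. One of these crossings therefore has $A(Y_j)^6\le C/(\delta\log y)$. The second bound in~\eqref{monotone} gives $A(y)^2\le C(\delta\log y)^{-1/3}+Cy^{-1/4}$, and the last term is dominated by the first.
\end{proof}

The part of $\Sigma$ above $Y_0$ consists of $2n$ arcs, each of which joins a turning point to an adjacent crossing. We call them \emph{quarter arcs}. An unforced pendulum with energy $-\sigma\in(-1,0)$ gains over a quarter arc the height
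\begin{equation}\label{P}
P(\sigma)=\int_0^{\sqrt{1-\sigma^2}}\frac{dr}{\sqrt{2(\sqrt{1-r^2}-\sigma)}}
=\int_0^1\bigg(\frac{\sqrt{1-v^2+\sigma^2v^2}+\sigma}{2(1-v^2)}\bigg)^{1/2}dv .
\end{equation}
Here $r=|\cos\theta|=v\sqrt{1-\sigma^2}$. The second formula extends $P$ to $[0,1]$, with $P(0)=\ell_0$ and $P(1)=\pi/2$. With $\omega=\sqrt{1-v^2}$, its numerator lies between $\omega+\sigma$ and $\omega+2\sigma$. The square root of the numerator thus lies between $\sqrt\omega+\sigma/3$ and $\sqrt\omega+\sigma/\sqrt\omega$. It is also Lipschitz in $\sigma\in[1/2,1]$, uniformly in $v$. Therefore
\begin{equation}\label{Pbounds}
P(\sigma)-\ell_0\asymp\sigma,\qquad|P(\sigma)-\pi/2|\le C(1-\sigma).
\end{equation}

\begin{lem}[Heights of the arcs]\label{lem:heights}
The following hold.
\begin{enumerate}
\item A quarter arc whose turning point has height $y$ and energy $-\sigma$ gains the height $(1+O(\delta y^{-1/2}))P(\sigma)$.
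\item We have $Y_0-\ell_0\asymp\delta^{2/3}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\theta_*$ and $A_*$ be the angle and the amplitude at the turning point, so that $\sin\theta_*=\sigma=1-A_*^2$. On the arc, $\theta$ moves monotonically between $\theta_*$ and $\pi/2$, and $Q\le C\delta/y$. Hence
\[
\tfrac12k^2=\sin\theta-\sigma+O\big(\delta y^{-1}|\theta-\theta_*|\big).
\]
Concavity of the sine gives $\sin\theta-\sigma\ge cA_*|\theta-\theta_*|$, and $A_*\ge cy^{-1/2}$. So $\frac12k^2=(1+O(\delta y^{-1/2}))(\sin\theta-\sigma)$. Since $dy=|d\cos\theta|/|k|$, the first item follows from~\eqref{P}.

Below $Y_0$ the angle increases, so
\[
Y_0-\delta=\int_0^{\pi/2}\frac{\sin\theta\,d\theta}{\sqrt{2(\sin\theta+E)}} .
\]
Here $-C_2\delta^{2/3}\le E\le0$ with $C_2$ absolute, by Lemmas~\ref{lem:film} and~\ref{lem:coreflow}. Angles $\theta\ge\pi/4$ occur only in the core, where $E\le-c_1\delta^{2/3}$. Comparison with~\eqref{ell0} gives the lower bound. For the upper bound, \eqref{filmsize} shows that the angles with $\sin\theta\le2C_2\delta^{2/3}$ account for a height of at most $C\delta$. For the other angles the integrand is at most $\sqrt{\frac12\sin\theta}\,(1+C_2\delta^{2/3}/\sin\theta)$. The integral of this function is at most $\ell_0+C\delta^{2/3}$.
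\end{proof}

\subsection{Synthesis}\label{sec:synthesis}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Let $\mathcal C_n$ be the image of $\mathcal F_n$ under $(\delta,\rho)\mapsto(\delta,L,X)$. By Propositions~\ref{prop:operator}, \ref{prop:connected}, and~\ref{prop:fingers}, it is a connected set of fingers of index $n$, and the first item holds.

The height $L$ is the sum of $Y_0$ and the heights of the $2n$ quarter arcs. Lemma~\ref{lem:core} gives $L\le C(n+1)$. By Lemma~\ref{lem:film}, the bound $|\dot E|\le C\delta/y$, and~\eqref{logsum}, the energy $-\sigma$ at each turning point satisfies
\[
c_1\delta^{2/3}\le\sigma\le C\big(\delta^{2/3}+\delta\log(n+1)\big).
\]
The second item now follows from Lemma~\ref{lem:heights} and the first estimate in~\eqref{Pbounds}, since the $O(\delta)$ errors are small compared with $\delta^{2/3}$.

For the third item we may assume that $n$ is large. The $j$th turning point has height at least $cj$. If $j\ge\sqrt n$, then Lemma~\ref{lem:decay} gives $1-\sigma\le C(\delta\log n)^{-1/3}$ there. By Lemma~\ref{lem:heights} and the second estimate in~\eqref{Pbounds}, the two quarter arcs next to this turning point have heights $\pi/2+O((\delta\log n)^{-1/3})$. The other arcs, together with $Y_0$, contribute $O(\sqrt n)$ to $L$. Dividing by $2n+1$ completes the proof.
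\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Given $\kappa\ge\pi^2/\delta_0^2$, let $\delta=\pi/\sqrt\kappa$. Choose a finger of this thickness from each $\mathcal C_n$, and let $L_n$ be the half width of its channel. These fingers have different indices, and by~\eqref{dictionary} they all have parameter $\kappa$. The third item of Theorem~\ref{thm1} gives $L_n/n\to\pi$. Hence $n(1-\lambda_n)=n\delta/L_n\to\kappa^{-1/2}$.

For the second item, let $\Lambda=(4B)^{-1/2}$. By~\eqref{dictionary}, $\Lambda$ is continuous on $\mathcal C_n$, and $L-\delta\le\Lambda\le L$. Fix a small $\varepsilon>0$. By Theorem~\ref{thm1}, the ratio $\Lambda/(2n+1)$ tends to $\ell_0$ as $\delta\to0$. At $\delta=\delta_0$ it exceeds $\pi/2-\varepsilon$ for all $n\ge n_\varepsilon$. Since $\mathcal C_n$ is connected, for such $n$ the ratio takes every value in $(\ell_0,\pi/2-\varepsilon)$.

Now let $B$ be small. Every integer $n$ with
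\[
\frac{\Lambda}{\pi/2-\varepsilon}<2n+1<\frac{\Lambda}{\ell_0}
\]
is then at least $n_\varepsilon$, so $\mathcal C_n$ contains a finger with parameter $B$. Counting these integers gives
\[
N(B)\ge\frac1{4\sqrt B}\Big(\frac1{\ell_0}-\frac1{\pi/2-\varepsilon}\Big)-1 .
\]
We let $B\to0$ and then $\varepsilon\to0$.
\end{proof}

\end{document}
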